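\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hg}{\hat{\fg}}
\newcommand{\ha}{\hat{\fa}}
\newcommand{\hW}{\widehat W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}{\overline}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newenvironment{thm}{{\bf Theorem.}\ \em}{\par}
\newenvironment{prop}{{\bf Proposition.}\ \em}{\par}
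\newenvironment{lem}{{\bf Lemma.}\ \em}{\par}
\newenvironment{cor}{{\bf Corollary.}\ \em}{\par}

\begin{document}
\setcounter{tocdepth}{1}

\title[Branching rules over affine Lie algebras]
{Branching rules for integrable modules over affine Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restriction of an integrable highest weight module over an affine
Lie algebra $\hg$ to the subalgebra $\ha$ attached to a reductive subalgebra
$\fa\subset\fg$. Two questions are involved: how fast the multiplicities grow,
and which irreducible $\ha$-modules occur. For the first, we prove for all pairs
and all levels the 1988 conjecture of Kac and Wakimoto that every non-zero
branching function has the largest possible growth. For the second, we show that
at level at least three the only obstruction is a congruence modulo the root
lattice, so that there are no ``maverick'' cosets at these levels. At level two
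we describe the exceptions in terms of involutions. No rationality or
cofiniteness of the coset is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a simply connected compact Lie group, let $A$ be a closed connected
subgroup, and let $\fg\supset\fa$ be their complexified Lie algebras. An
irreducible integrable highest weight module $L(\Lambda)$ of level $k$ over the
affine Lie algebra $\hg$ is completely reducible over $\ha$:
\begin{equation}\label{dec}
L(\Lambda)=\bigoplus_{\lambda}L_{\fa}(\lambda)\otimes U(\Lambda,\lambda).
\end{equation}
The multiplicity spaces carry the coset Virasoro operators $T_n$ of~\cite{GKO},
with central charge $c\geq0$. Their normalized characters
$$b^{\Lambda}_{\lambda}(\tau)=\tr_{U(\Lambda,\lambda)}e^{2\pi i\tau(T_0-c/24)}$$
are called branching functions. These are modular functions~\cite{KP},
\cite{KW}, and from this Kac and Wakimoto derived the asymptotics
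\begin{equation}\label{asym}
b^{\Lambda}_{\lambda}(is)=e^{\pi c/12s}
\bigl(b(\Lambda,\lambda)+O(e^{-\kappa/s})\bigr)\quad\text{as } s\downarrow0,
\end{equation}
where $\kappa>0$ and
\begin{equation}\label{coef}
b(\Lambda,\lambda)=\sum_{M,\mu}Z(M,\mu)\,S_{\Lambda M}\,\ol{\dot S_{\lambda\mu}}.
\end{equation}
Here $S,\dot S$ are the modular matrices of $\hg,\ha$, and $Z(M,\mu)$ is the
dimension of the kernel of $T_0$ in $U(M,\mu)$. One calls $(M,\mu)$ a
{\em vacuum pair} if $Z(M,\mu)\neq0$.

This paper deals with two problems raised by these formulas.

The first one is that the finite sum~(\ref{coef}) has complex terms, and may
vanish. Kac and Wakimoto conjectured in~\cite{KW}, Section 2, that it never does
so for a non-zero branching function:
\begin{equation}\label{KWC}
U(\Lambda,\lambda)\neq0\ \Longrightarrow\ b(\Lambda,\lambda)>0.
\end{equation}
We refer to~(\ref{KWC}) as the KW-conjecture. It holds when $\fa$ is a Cartan
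subalgebra~\cite{KP}, and for diagonal embeddings, that is, for tensor
products~\cite{KW}. Xu~\cite{X1}, \cite{X2} deduced it from the cofiniteness of
the coset conformal net and related conditions, which he verified for several
infinite series. He also showed that the individual terms of~(\ref{coef}) need
not be non-negative. Dong, Ren and Xu~\cite{DRX} obtained positivity by
categorical methods when the coset vertex algebra is rational and
$C_2$-cofinite. As far as we know, these finiteness properties have not been
established for general cosets, and~(\ref{KWC}) has remained open.

The second problem is to decide which $\lambda$ occur in~(\ref{dec}). Let $Q$ be
the root lattice of $\fg$ and let $\fh_{\fa}$ be a Cartan subalgebra of $\fa$.
An obvious necessary condition is
\begin{equation}\label{cong}
\lambda\in(\Lambda+Q)|_{\fh_{\fa}}.
\end{equation}
In conformal field theory it is usually assumed, following~\cite{Ge}, \cite{MS},
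\cite{SY}, that all vacuum pairs come from the center of $G$, and hence
that~(\ref{cong}) is sufficient. This fails for conformal embeddings, which
have level one. Dunbar and Joshi~\cite{DJ} found that it also fails for some
pairs of level two, the smallest being $SU(3)\supset SO(3)$, and they called
such cosets {\em maverick}. Further examples appear in~\cite{PSW}, and a
categorical interpretation in~\cite{FFRS}. We know of no earlier bound on the
level of a maverick coset.

In Section~\ref{sect4} we prove that there are none above level two. More
precisely, if $\fg$ is simple, $\fa\neq\fg$ and $k\geq3$, then
$L_{\fa}(\lambda)$ occurs in $L(\Lambda)$ if and only if~(\ref{cong}) holds, and
in this case
\begin{equation}\label{main}
b(\Lambda,\lambda)=|\Gamma|\,S_{\Lambda0}\,\dot S_{\lambda0},
\end{equation}
where $\Gamma$ is an explicit finite abelian group. Theorem~\ref{thmB} gives
this for semisimple $\fg$ as well.

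In Section~\ref{sect5} we find all vacuum pairs for simple $\fg$ and $k=2$.
They come from the elements of $A$ which act on $\fg$ with square one and satisfy
the dimension identity~(\ref{dim}).

In Section~\ref{sect6} we prove the KW-conjecture for all pairs $(G,A)$ and all
levels. Consequently, $L_{\fa}(\lambda)$ occurs in $L(\Lambda)$ exactly when the
sum~(\ref{coef}) is non-zero. For simple $\fg$ the second problem is thereby
solved at every level $k\geq2$. At level one we prove~(\ref{KWC}), but we do not
determine the vacuum pairs.

Our method shares its use of the Casimir operator and of dominance with the one
used by Gorelik and Kac~\cite{GK},
\S\S~4.2, 6.1, 6.4, to prove character formulas for affine Lie superalgebras.
They examine a maximal element of the support of a series. This element is
dominant for a subalgebra over which the module is integrable, and it satisfies a
quadratic equation given by the Casimir operator. Dominance splits the equation
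into non-negative terms, all of which must vanish. We apply a Casimir inequality to the
support of an $\ha$-highest weight vector killed by $T_0$, which is a difference
of two Casimir operators. The splitting into non-negative terms needs two new
facts: the barycenter of the support lies in $\fh_{\fa}$, and a trace inequality
for automorphisms of $\fg$ holds (see the Appendix). The latter is the source of
the bound $k\geq3$. In Section~\ref{sect6} we use maximal elements of supports,
which also appear in~\cite{GK}, \S~2.2, to bound the order of vanishing of vertex
operators. We also rely on ideas from~\cite{K1}, \cite{KW} and~\cite{FK}, which
are pointed out where they are used.

\section{Preliminaries}\label{sect2}

For the facts on affine Lie algebras recalled below see~\cite{K1}, Chapters
11--13; for vertex algebras see~\cite{K2}. On a simple Lie algebra we denote by
$(-|-)$ the invariant form for which long roots have square length $2$. The
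Killing form is then $2h^{\vee}(-|-)$, where $h^{\vee}$ is the dual Coxeter
number.

\subsection{Notation}
Write $\fg=\bigoplus_r\fg_r$ as a sum of simple ideals, with projections
$\pr_r$. A {\em level} is a collection $k=(k_r)$ of positive integers. We fix it
and set $(-,-):=\sum_rk_r(-|-)_r$. Thus in all $\hg$-modules below
$$[y_m,y'_n]=[y,y']_{m+n}+m\delta_{m,-n}(y,y'),\qquad y,y'\in\fg.$$

We call $\fm\subset\fg$ a {\em closed} subalgebra if it is the complexified Lie
algebra of a closed connected subgroup of $G$. We shall need three of them:
$$\fa\ \subset\ \fb:=\bigoplus_r\pr_r\fa\ \subset\ \fg.$$
Write $\fm=\fz_{\fm}\oplus\bigoplus_i\fm_i$, where $\fz_{\fm}$ is the center and
the $\fm_i$ are simple, with dual Coxeter numbers $h_i^{\vee}$. On $\fm_i$ one
has $(-,-)=l_i(-|-)$ for a positive integer $l_i$, the level of $\fm_i$.

Let $\fh_{\fm}$ be $\sqrt{-1}$ times the Lie algebra of a maximal torus. It is a
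Euclidean space with respect to $(-,-)$. We choose the tori so that
$\fh_{\fa}\subset\fh_{\fb}\subset\fh:=\fh_{\fg}$, and we choose positive roots
for each $\fm$ arbitrarily. Roots are viewed as linear functions, while
{\em weights of modules are identified with elements of $\fh_{\fm}$ by means of
$(-,-)$}. Restriction of weights then becomes orthogonal projection.

Let $Q^{\vee}_{\fm}$ be the coroot lattice of $\fm$. The affine Weyl group
$\hW_{\fm}$ is generated by the Weyl group and the translations by
$Q^{\vee}_{\fm}$. Each of its orbits in $\fh_{\fm}$ meets the set
$$\cA_{\fm}:=\{x\in\fh_{\fm}\,|\ 0\leq\alpha(x)\leq1
\text{ for all positive roots }\alpha\text{ of }\fm\}$$
exactly once. For $x\in\fh$ we denote by $x^+$ the point of $\hW_{\fg}x$ lying in
$\cA_{\fg}$.

Set $Q^{\vee}:=Q^{\vee}_{\fg}$, and let $P^{\vee}\subset\fh$ be the lattice on
which all roots of $\fg$ take integer values. Note that
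$(P^{\vee}|Q^{\vee})\subset\ZZ$ for each simple ideal. Since $G$ is simply
connected and the subgroup is closed, $Q^{\vee}_{\fm}\subset Q^{\vee}$ and the
lattice $N_{\fm}:=Q^{\vee}\cap\fz_{\fm}$ spans $\fz_{\fm}$. Put
$$P_+(\fm):=\{\lambda\in\cA_{\fm}\,|\ (\lambda,Q^{\vee}_{\fm}+N_{\fm})\subset\ZZ\}.$$
The group $N_{\fm}$ acts on $P_+(\fm)$ by translations, with finitely many
orbits. We write $N:=N_{\fa}$.

\subsection{Modules}
For $\lambda\in P_+(\fm)$ let $L_{\fm}(\lambda)$ be the irreducible highest
weight $\hat{\fm}$-module with highest weight $\lambda$. It is the tensor
product of a Fock module for $\hat{\fz}_{\fm}$ and of integrable modules of level
$l_i$ for the $\hat{\fm}_i$. It carries a positive definite contravariant
Hermitian form $\langle-,-\rangle$ and the Sugawara operators $L_n^{\fm}$. We
write $L(\Lambda):=L_{\fg}(\Lambda)$. The module $V:=L(0)$ is a vertex algebra
with vacuum vector $\one$, and each $L(\Lambda)$ is a $V$-module.

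In~(\ref{dec}) the sum is over $\lambda\in P_+(\fa)$, and we take for
$U(\Lambda,\lambda)$ the space of $\ha$-highest weight vectors of weight
$\lambda$ in $L(\Lambda)$.

\subsubsection{}\label{coset}
Let $\fm'\subset\fm$ be closed subalgebras. By~\cite{GKO}, the operators
$L_n^{\fm}-L_n^{\fm'}$ commute with $\hat{\fm}'$ and define a unitary positive
energy representation of the Virasoro algebra on $L(\Lambda)$. In particular,
$L_0^{\fm}-L_0^{\fm'}$ is diagonalizable with non-negative eigenvalues.

We set $T_n:=L_n^{\fg}-L_n^{\fa}$. If $T_0v=0$, then $T_1v=0$, since $-1$ is not
an eigenvalue of $T_0$. Then also $T_{-1}v=0$, since
$\|T_{-1}v\|^2=2\langle T_0v,v\rangle$.

\subsection{Modular transformations}
The matrix $\dot S$ is indexed by $P_+(\fa)/N$. It is the tensor product of the
Kac--Peterson matrices of the $\hat{\fa}_i$ of levels $l_i$ and of the matrix
$|N^*/N|^{-1/2}e^{-2\pi i(\lambda,\mu)}$ for the center, where $N^*$ is the dual
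lattice. The matrix $S$ for $\fg$ is defined in the same way. These matrices are
symmetric and unitary, and they have the following standard properties:
\begin{equation}\label{Sprop}
\dot S_{\lambda0}>0,\qquad
\dot S_{\lambda x}=e^{-2\pi i(\lambda,x)}\dot S_{\lambda0}
\end{equation}
for each $x\in P_+(\fa)$ on which all roots of $\fa$ are integral. The same holds
for $S$.

\subsubsection{}\label{modular}
\begin{thm}
{\rm(\cite{KP}, \cite{KW}.)} The series $b^{\Lambda}_{\lambda}(\tau)$ converge on
the upper half-plane, depend only on $\lambda$ modulo $N$, and satisfy
$$b^{\Lambda}_{\lambda}(-1/\tau)=\sum_{M\in P_+(\fg)}\ \sum_{\mu\in P_+(\fa)/N}
S_{\Lambda M}\,\ol{\dot S_{\lambda\mu}}\;b^M_{\mu}(\tau).$$
\end{thm}

\subsubsection{}
Taking $\tau=i/s$ and using $T_0\geq0$, one obtains~(\ref{asym})
and~(\ref{coef}), with $\mu$ running over $P_+(\fa)/N$. By~(\ref{asym}) each
$b(\Lambda,\lambda)$ is real and non-negative. Since $Z(0,0)\geq1$,
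formula~(\ref{Sprop}) gives
\begin{equation}\label{b00}
b(0,0)>0.
\end{equation}

\section{Casimir inequalities}\label{sect3}

\subsection{The functions $E_{\fm}$ and $F_{\fm}$}
For $s\in\RR$ with fractional part $\{s\}$ put $\phi(s):=\{s\}(1-\{s\})$. This
function is even, $1$-periodic and non-negative, and it vanishes exactly on
$\ZZ$. It is familiar from the formula for the energy of a twisted vacuum. For
$x\in\fh_{\fm}$ set
$$\Phi_{\fm_i}(x):=\sum_{\alpha}\phi(\alpha(x)),$$
where $\alpha$ runs over the positive roots of $\fm_i$, and
$$E_{\fm}(x):=\sum_i\frac{l_i}{l_i+h_i^{\vee}}\,\Phi_{\fm_i}(x),\qquad
F_{\fm}(x):=\tfrac12\bigl((x,x)+E_{\fm}(x)\bigr).$$
Clearly, $E_{\fm}$ is $\hW_{\fm}$-invariant.

\subsubsection{}\label{lemF}
\begin{lem}
(i) The function $F_{\fm}$ is strictly convex.

(ii) On the highest weight vector of $L_{\fm}(\lambda)$ the operator $L_0^{\fm}$
acts by $F_{\fm}(\lambda)$.
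\end{lem}
\begin{proof}
It suffices to treat the center and the simple ideals separately, and for the
center both claims are clear. Let $\fm$ be simple of level $l$. Since
$\sum_{\alpha>0}\alpha(x)^2=h^{\vee}(x|x)$, we have
$$2(l+h^{\vee})F_{\fm}(x)=l^2(x|x)+l\sum_{\alpha>0}\psi(\alpha(x)),
\qquad\psi(s):=s^2+\phi(s).$$
The function $\psi$ is the piecewise linear interpolation of $s^2$ at the
integers, so it is convex. This gives (i). On $[0,1]$ one has $\psi(s)=s$. Hence
for $x\in\cA_{\fm}$ and the linear function $\xi:=(x,-)=l(x|-)$ we get
\begin{equation}\label{Falc}
2(l+h^{\vee})F_{\fm}(x)=(\xi|\xi+2\rho),
\end{equation}
which is the usual formula for the lowest eigenvalue of $L_0^{\fm}$.
\end{proof}

\subsection{Weights of $L_{\fm}(\lambda)$}
Denote by $m_{\lambda}(x,e)$ the dimension of the space of vectors in
$L_{\fm}(\lambda)$ of weight $x\in\fh_{\fm}$ on which $L_0^{\fm}=e$. The next
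lemma is a reformulation of the Casimir inequality of~\cite{K1},
Proposition 11.4.

\subsubsection{}\label{lemCas}
\begin{lem}
If $e<F_{\fm}(x)$, then $m_{\lambda}(x,e)=0$. If $e=F_{\fm}(x)$, then
$m_{\lambda}(x,e)$ is $1$ for $x\in\hW_{\fm}\lambda$, and is $0$ otherwise.
\end{lem}
\begin{proof}
For a Fock module this is clear, and the statement passes to tensor products. So
let $\fm$ be simple of level $l$. The group $\hW_{\fm}$ acts on the pairs $(x,e)$,
preserving $e-\frac12(x,x)$ and $m_{\lambda}$. It therefore preserves
$e-F_{\fm}(x)$, and we may assume that $x\in\cA_{\fm}$.

Suppose that $m_{\lambda}(x,e)\neq0$, and consider the affine weights
$$\hat\xi=l\Lambda_0+(x,-)-e\delta,\qquad
\hat\lambda=l\Lambda_0+(\lambda,-)-F_{\fm}(\lambda)\delta.$$
Both are dominant, and $\hat\lambda-\hat\xi$ is a sum of simple roots.
By~(\ref{Falc}),
$$2(l+h^{\vee})(e-F_{\fm}(x))=\|\hat\lambda+\hat\rho\|^2-\|\hat\xi+\hat\rho\|^2
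=(\hat\lambda+\hat\xi+2\hat\rho\,|\,\hat\lambda-\hat\xi).$$
The right-hand side is positive unless $\hat\xi=\hat\lambda$.
\end{proof}

\subsection{Comparison of $E_{\fa}$ and $E_{\fg}$}
Consider the following conditions on $(\fg,\fa,k)$:

\smallskip
(A) for each $r$, either $k_r\geq2$ or $\pr_r\fa=\fg_r$;

(B) for each $r$, one has $\fg_r\not\subset\fa$, and either $k_r\geq3$ or
$\pr_r\fa=\fg_r$.
\smallskip

For simple $\fg$ and $\fa\neq\fg$ they mean $k\geq2$ and $k\geq3$ respectively.
The requirement $\fg_r\not\subset\fa$ is harmless, since a common ideal of $\fg$
and $\fa$ splits off from~(\ref{dec}).

If $\fg$ is simple, we denote by $j_i$ the Dynkin index of $\fa_i$ in $\fg$ and
put $\gamma_i:=h_i^{\vee}/j_i$. Then $l_i=kj_i$, and the Killing form of $\fa_i$
is the restriction of $2\gamma_i(-|-)$. The difference of the Killing forms of
$\fg$ and $\fa_i$ is the trace form of $\fa_i^{\perp}$, so
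\begin{equation}\label{gam}
\gamma_i<h^{\vee}\quad\text{if }\fa\neq\fg.
\end{equation}
For $x\in\fh_{\fa}$ set $\sigma_x:=\exp(2\pi i\ad x)$. Let $\fg^-$ and $\fa_i^-$
be the $(-1)$-eigenspaces of $\sigma_x$ in $\fg$ and $\fa_i$.

\subsubsection{}\label{propE}
\begin{prop}
Assume (A), and let $x\in\fh_{\fa}$.

(i) One has $E_{\fa}(x)\leq E_{\fg}(x)$.

(ii) If (B) holds, then equality takes place if and only if $x\in P^{\vee}$.

(iii) If $\fg$ is simple, $\fa\neq\fg$ and $k=2$, then equality takes place if
and only if $2x\in P^{\vee}$ and
\begin{equation}\label{dim}
\frac{\dim\fg^-}{2+h^{\vee}}=\sum_i\frac{\dim\fa_i^-}{2+\gamma_i}.
\end{equation}
\end{prop}
\begin{proof}
If $x\in P^{\vee}$, then $E_{\fa}(x)=E_{\fg}(x)=0$, because the roots of $\fa$
are restrictions of roots of $\fg$. This is the ``if'' part of (ii).

First let $\fg$ be simple and $\fa\neq\fg$. Put
$c_i(k):=(k+h^{\vee})/(k+\gamma_i)$. Then
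\begin{equation}\label{diff}
E_{\fg}(x)-E_{\fa}(x)=\frac{k}{k+h^{\vee}}
\Bigl(\Phi_{\fg}(x)-\sum_ic_i(k)\Phi_{\fa_i}(x)\Bigr).
\end{equation}
The Fourier expansion $\phi(s)=\sum_{n\geq1}(1-\cos2\pi ns)/\pi^2n^2$ gives
$$\Phi_{\fs}(x)=\sum_{n\geq1}\frac{\tr_{\fs}(1-\sigma_x^n)}{2\pi^2n^2}
\qquad\text{for }\fs=\fg,\ \fa_i.$$
Applying Lemma~\ref{lemtr} of the Appendix to each $\sigma_x^n$, we obtain
\begin{equation}\label{lev2}
\Phi_{\fg}(x)\geq\sum_ic_i(2)\Phi_{\fa_i}(x).
\end{equation}
By the same lemma, equality in~(\ref{lev2}) forces $\sigma_x^2=1$, that is,
$2x\in P^{\vee}$. For such $x$ one has $\Phi_{\fs}(x)=\frac18\dim\fs^-$. This
proves (iii).

By~(\ref{gam}), $c_i(k)$ is strictly decreasing in $k$, so (i) follows
from~(\ref{diff}) and~(\ref{lev2}). If $k\geq3$ and~(\ref{diff}) vanishes,
then~(\ref{lev2}) forces $\Phi_{\fa_i}(x)=0$ for all $i$. Then
$\Phi_{\fg}(x)=0$, which means $x\in P^{\vee}$. This proves (ii).

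Now let $\fg$ be arbitrary. The above, applied to $\pr_r\fa\subset\fg_r$, gives
$E_{\fb}(x)\leq E_{\fg}(x)$. The simple ideals of $\fb$ are the non-zero
$\pr_r\fa_i$. Let $l_{ir}$ be their levels, with $l_{ir}=0$ if $\pr_r\fa_i=0$.
Then $l_i=\sum_rl_{ir}$, and
$$E_{\fb}(x)-E_{\fa}(x)=\sum_i\Bigl(\sum_r\frac{l_{ir}}{l_{ir}+h_i^{\vee}}
-\frac{l_i}{l_i+h_i^{\vee}}\Bigr)\Phi_{\fa_i}(x).$$
The coefficient of $\Phi_{\fa_i}(x)$ is non-negative, and it is positive if
$\fa_i$ has at least two non-zero projections. This proves (i).

Finally, assume (B) and $E_{\fa}(x)=E_{\fg}(x)$, and fix $r$. If
$\pr_r\fa\neq\fg_r$, then $\Phi_{\fg_r}(x)=0$ by the simple case. Otherwise some
$\fa_i$ projects isomorphically onto $\fg_r$. Since $\fa_i\neq\fg_r$, it has
another non-zero projection, and so $\Phi_{\fg_r}(x)=\Phi_{\fa_i}(x)=0$. Hence
$x\in P^{\vee}$.
\end{proof}

\section{Vacuum pairs and the branching rule in the case $k\geq3$}\label{sect4}

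\subsection{Main results}
Set
$$\Gamma:=(P^{\vee}\cap\fh_{\fa})/(Q^{\vee}_{\fa}+N).$$
This is a finite abelian group.

\subsubsection{}\label{thmA}
\begin{thm}
Assume (A). Let $M\in P_+(\fg)$ and $\mu\in P_+(\fa)$. Then $Z(M,\mu)=1$ if
$M=\mu^+$ and $E_{\fa}(\mu)=E_{\fg}(\mu)$, and $Z(M,\mu)=0$ otherwise.
\end{thm}

\subsubsection{}\label{thmB}
\begin{thm}
Assume (B). The vacuum pairs are the pairs $(x^+,x)$ with
$x\in P^{\vee}\cap\cA_{\fa}$. For $\Lambda\in P_+(\fg)$ and
$\lambda\in P_+(\fa)$, the module $L_{\fa}(\lambda)$ occurs in $L(\Lambda)$ if
and only if~(\ref{cong}) holds. In this case $b(\Lambda,\lambda)$ is given
by~(\ref{main}).
\end{thm}

\subsection{The barycenter of the support}
Let $\fp$ be the orthogonal complement of $\fa$ in $\fg$.

\subsubsection{}\label{lembar}
\begin{lem}
Assume (A). If $v\in L(M)$ and $T_0v=0$, then $\langle p_0v,v\rangle=0$ for all
$p\in\fp$.
\end{lem}
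\begin{proof}
Identify $\fg$ with the degree one component of $V$ by $y\mapsto y_{-1}\one$, and
let $H$ be the restriction of $T_0$ to it. The operator $H$ is self-adjoint and
kills $\fa$. We claim that its kernel is exactly $\fa$, so that its image is
$\fp$.

By~\S~\ref{coset}, $H$ is the sum of two non-negative operators
$$H'=L_0^{\fg}-L_0^{\fb},\qquad H''=L_0^{\fb}-L_0^{\fa}.$$
If $y$ is orthogonal to a closed subalgebra $\fm$, then $y_{-1}\one$ is killed by
the positive modes of $\hat{\fm}$, and only the zero modes contribute to
$L_0^{\fm}y_{-1}\one$. Hence on $\fg_r\cap\fb^{\perp}$ we have
$$H'=1-\sum_i\frac{\Omega_i}{2(k_r+\gamma_i)}.$$
Here the $\Omega_i$ are the Casimir operators, with respect to $(-|-)_r$, of the
simple ideals and of the center of $\pr_r\fa$. The numbers $\gamma_i$ refer to
the pair $\pr_r\fa\subset\fg_r$, with $\gamma_i=0$ for the center. The $\Omega_i$
commute, are non-negative, and do not depend on $k_r$. For $k_r=1$ the displayed
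operator is non-negative by~\S~\ref{coset}. It is therefore positive definite for
$k_r\geq2$. Since $H'$ kills $\fb$, condition (A) implies that the kernel of $H'$
is $\fb$. So the kernel of $H$ lies in $\fb$.

As an $\fa$-module, $\fb$ is a sum of trivial modules and of copies of the
$\fa_i$. Hence the eigenvalues of $H=1-L_0^{\fa}$ on $\fb\cap\fp$ are among the
numbers $1$ and $1-h_i^{\vee}/(l_i+h_i^{\vee})$, which are non-zero. This proves
the claim.

Let $y\in\fg\subset V$. We have $T_1y=0$, because $T_1y\in\CC\one$ and
$T_{-1}\one=0$. The commutator formula for $V$-modules then reads
$$[T_n,y_m]=(T_{-1}y)_{(m+n+1)}+(n+1)(Hy)_{m+n},$$
where $u_{(j)}$ is the coefficient of $z^{-j-1}$ in $Y(u,z)$. Consequently,
$$(Hy)_0=[T_1,y_{-1}]-[T_0,y_0].$$
By~\S~\ref{coset}, $T_0v=T_{\pm1}v=0$. Hence $\langle(Hy)_0v,v\rangle=0$, and
$Hy$ runs over all of $\fp$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

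\subsubsection{}
Let $v\in U(M,\mu)$ be a unit vector with $T_0v=0$. By Lemma~\ref{lemF} (ii),
$$L_0^{\fg}v=L_0^{\fa}v=F_{\fa}(\mu)v.$$
Write $v=\sum_{\xi}v_{\xi}$, where $v_{\xi}\neq0$ has weight $\xi\in\fh$. For
$y\in\fh$ we have
$$\sum_{\xi}\|v_{\xi}\|^2(\xi,y)=\langle y_0v,v\rangle.$$
If $y\in\fh_{\fa}$, the right-hand side is $(\mu,y)$. Let $y$ be orthogonal to
$\fh_{\fa}$. It commutes with $\fh_{\fa}$, so it is also orthogonal to the root
spaces of $\fa$. Thus $y\in\fp$, and the right-hand side is zero by
Lemma~\ref{lembar}. We conclude that
$$\sum_{\xi}\|v_{\xi}\|^2\,\xi=\mu.$$

Now apply, in this order, Lemma~\ref{lemCas} for $\fg$, Lemma~\ref{lemF} (i) and
Proposition~\ref{propE} (i):
$$F_{\fa}(\mu)\ \geq\ \sum_{\xi}\|v_{\xi}\|^2F_{\fg}(\xi)\ \geq\ F_{\fg}(\mu)
\ \geq\ F_{\fa}(\mu).$$
All three inequalities must be equalities. The last one gives
$E_{\fa}(\mu)=E_{\fg}(\mu)$. By strict convexity, the middle one gives
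$v=v_{\mu}$. Thus $v$ has weight $\mu\in\fh$ and $L_0^{\fg}v=F_{\fg}(\mu)v$. By
Lemma~\ref{lemCas}, $M=\mu^+$ and such vectors form a line. Hence $Z(M,\mu)=1$.

\subsubsection{}
Conversely, assume that $M=\mu^+$ and $F_{\fa}(\mu)=F_{\fg}(\mu)$. By
Lemma~\ref{lemCas} there is a non-zero $v\in L(M)$ of weight $\mu$ with
$L_0^{\fg}v=F_{\fa}(\mu)v$. Decompose it according to~(\ref{dec}) and to the
eigenvalues of $L_0^{\fa}$ and $T_0$. Each component has $\fh_{\fa}$-weight $\mu$,
so on it $L_0^{\fa}\geq F_{\fa}(\mu)$ by Lemma~\ref{lemCas} for $\fa$. Also
$T_0\geq0$, and $L_0^{\fa}+T_0=F_{\fa}(\mu)$. Hence $T_0v=0$ and
$L_0^{\fa}v=F_{\fa}(\mu)v$. Since $\mu\in\cA_{\fa}$, Lemma~\ref{lemCas} for $\fa$
shows that $v\in U(M,\mu)$.\qed

\subsection{Proof of Theorem~\ref{thmB}}
If $x\in P^{\vee}\cap\cA_{\fa}$, then $(x,Q^{\vee})\subset\ZZ$, so
$x\in P_+(\fa)$ and $x^+\in P_+(\fg)$. The description of the vacuum pairs now
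follows from Theorem~\ref{thmA} and Proposition~\ref{propE} (ii), and each of
them has $Z=1$.

Let $x\in P^{\vee}\cap\fh_{\fa}$. The roots of $\fa$ and of $\fg$ are integral on
$x$, so
$$\hW_{\fa}x=x+Q^{\vee}_{\fa},\qquad\hW_{\fg}x=x+Q^{\vee}.$$
The first equality identifies $(P^{\vee}\cap\cA_{\fa})/N$ with $\Gamma$. The
second one gives $(\Lambda,x^+-x)\in\ZZ$. By~(\ref{coef}) and~(\ref{Sprop}),
$$b(\Lambda,\lambda)=S_{\Lambda0}\,\dot S_{\lambda0}
\sum_{x\in\Gamma}e^{2\pi i(\lambda-\Lambda,x)}.$$
The summand is a character of $\Gamma$. If~(\ref{cong}) holds, this character is
trivial. We then obtain~(\ref{main}), and so $U(\Lambda,\lambda)\neq0$.
If~(\ref{cong}) fails, then $U(\Lambda,\lambda)=0$, since all weights of
$L(\Lambda)$ lie in $\Lambda+Q$.\qed

\subsection{Remark}
Under (A), Theorem~\ref{thmA} for $M=0$ shows that the kernel of $T_0$ in $V$ is
$\bigoplus L_{\fa}(\mu)$, where $\mu$ runs over $Q^{\vee}\cap\cA_{\fa}$. This
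kernel is the double commutant of $\ha$ in $V$. Thus for simple $\fg$ and
$k\geq2$ the double commutant is always an extension by simple currents.

\section{The case $k=2$}\label{sect5}

In this section $\fg$ is simple, $\fa\neq\fg$ and $k=2$.

\subsection{Main result}
Let $X$ be the set of $x\in\cA_{\fa}$ such that $2x\in P^{\vee}$
and~(\ref{dim}) holds. It contains $P^{\vee}\cap\cA_{\fa}$, and the set $X/N$ is
finite.

\subsubsection{}\label{thm2}
\begin{thm}
The vacuum pairs are the pairs $(x^+,x)$ with $x\in X$, and
$$b(\Lambda,\lambda)=\sum_{x\in X/N}S_{\Lambda x^+}\,\ol{\dot S_{\lambda x}}.$$
In particular, there is a vacuum pair not coming from $P^{\vee}$ if and only if
some element of $A$ acts on $\fg$ as an automorphism of order two
satisfying~(\ref{dim}).
\end{thm}
\begin{proof}
If $2x\in P^{\vee}$, then $(x,Q^{\vee})=(2x|Q^{\vee})\subset\ZZ$. Hence
$X\subset P_+(\fa)$, and $x^+\in P_+(\fg)$ for $x\in X$. It remains to apply
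Theorem~\ref{thmA} and Proposition~\ref{propE} (iii). For the last claim, recall
that each element of $A$ is conjugate in $A$ to $\exp(2\pi ix)$ with
$x\in\cA_{\fa}$.
\end{proof}

\subsection{Examples}

\subsubsection{}
Let $G=SU(n)$ and $A=SO(n)$, $n\geq3$. Here $h^{\vee}=n$ and
$\gamma_i=(n-2)/2$. Take a diagonal element of $A$ with $r$ entries $-1$, where
$r$ is even and $0<r<n$. Then $\dim\fg^-=2r(n-r)$ and
$\sum_i\dim\fa_i^-=r(n-r)$, so~(\ref{dim}) holds. We recover a series of maverick
cosets from~\cite{DJ}. Thus the bound $k\geq3$ in Theorem~\ref{thmB} is sharp.

\subsubsection{}
Take $n=3$ in the previous example. Then $\fa=\mathfrak{sl}_2$ has level $8$, and
$X$ consists of the matrices $\operatorname{diag}(s,0,-s)$ with $s=0,\frac12,1$.
The corresponding vacuum pairs are
$$(0,\ \text{spin }0),\qquad(\text{adjoint},\ \text{spin }2),\qquad
(0,\ \text{spin }4).$$
If $\lambda$ is the weight of the $d$-dimensional $\mathfrak{sl}_2$-module,
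$1\leq d\leq9$, we get
$$b(0,\lambda)=\frac{S_{00}}{\sqrt5}\Bigl(\sin\frac{\pi d}{10}
+2\cos\frac{\pi}{5}\,\sin\frac{\pi d}{2}+\sin\frac{9\pi d}{10}\Bigr).$$
This is non-zero exactly for $d=1,5,9$. By Theorem~\ref{thmKW} below, only these
modules occur in $V$, although $d=3,7$ also satisfy~(\ref{cong}).

\subsubsection{}
Let $G=Spin(n+1)$ and $A=Spin(n)$, $n\geq5$. An element of $A$ acting on $\fg$
with order two has $r$ eigenvalues $-1$ in $\CC^n$, where $r>0$, and its other
eigenvalues are $1$. The two sides of~(\ref{dim}) are $r-r^2/(n+1)$ and
$r-r^2/n$. Hence $X=P^{\vee}\cap\cA_{\fa}$, and the conclusion of
Theorem~\ref{thmB} holds for this pair at level two as well.

\section{Proof of the KW-conjecture for arbitrary level}\label{sect6}

In this section there are no restrictions on $\fg$, $\fa$ and $k$.

\subsection{Main result}

\subsubsection{}\label{thmKW}
\begin{thm}
Let $\Lambda\in P_+(\fg)$ and $\lambda\in P_+(\fa)$. Then
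$U(\Lambda,\lambda)\neq0$ if and only if $b(\Lambda,\lambda)>0$.
\end{thm}

\subsubsection{Outline of the proof}
By~(\ref{b00}), the claim holds for the coset vertex algebra $U(0,0)$. We shall
embed its graded components into $U(\Lambda,\lambda)$, with a small shift of
degree, by means of $u\mapsto Y(u,z)w$. It is known that $Y(u,z)w\neq0$ for all
non-zero $u$ and $w$, see~\cite{DL}, Proposition 11.9. What we need is an upper
bound for the order of this series in $z$. We prove such a bound for lattice
vertex algebras in~\S~\ref{lattice} and transfer it to $V$ in~\S~\ref{transfer}.

For a Laurent series $f(z)$ we denote by $\ord f$ the least exponent of $z$ with
a non-zero coefficient, and we put $\ord0=+\infty$.

\subsection{Lattice vertex algebras}\label{lattice}
Let $\cL$ be a positive definite even lattice with scalar product
$\alpha\cdot\beta$ and dual lattice $\cL^*$. Let $\cS$ be the polynomial algebra
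on the variables $y_{-m}$, where $m\geq1$ and $y$ runs over a basis of
$\CC\otimes\cL$. The lattice vertex algebra $V_{\cL}=\cS\otimes\CC[\cL]$ acts on
$V_{\cL^*}=\cS\otimes\CC[\cL^*]$, see~\cite{K2}, Chapter 5. The conformal weight
of $y^1_{-m_1}\cdots y^p_{-m_p}\otimes e^{\alpha}$ is
$m_1+\dots+m_p+\frac12\alpha\cdot\alpha$.

\subsubsection{}\label{lemord}
\begin{lem}
Let $u\in V_{\cL}$ and $w\in V_{\cL^*}$ be non-zero vectors of conformal weights
$n$ and $d$. Then $\ord Y(u,z)w\leq2\sqrt{nd}$.
\end{lem}
\begin{proof}
Write $u=\sum u_{\alpha}\otimes e^{\alpha}$ and
$w=\sum w_{\beta}\otimes e^{\beta}$. Fix a total order on $\cL^*$ compatible with
addition, and let $\alpha,\beta$ be the maximal elements of the supports of
$u,w$. The $e^{\alpha+\beta}$-component of $Y(u,z)w$ is then
$Y(u_{\alpha}\otimes e^{\alpha},z)(w_{\beta}\otimes e^{\beta})$. Up to a non-zero
constant, it equals
$$z^{\alpha\cdot\beta}\,E_+(z)\,\Psi(z)\otimes e^{\alpha+\beta},\qquad
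E_{\pm}(z):=\exp\Bigl(\pm\sum_{m>0}\alpha_{\mp m}z^{\pm m}/m\Bigr),$$
where $\Psi(z)\in\cS((z))$ is linear in $u_{\alpha}$. For a monomial
$u_{\alpha}=y^1_{-m_1}\cdots y^p_{-m_p}$ it is given by
$$\Psi(z)=\sum_{I\subset\{1,\dots,p\}}\
\prod_{i\in I}\partial^{(m_i-1)}y^i(z)_+\cdot E_-(z)
\prod_{i\notin I}\partial^{(m_i-1)}y^i(z)_-\ w_{\beta}.$$
Here $\partial^{(m)}=\partial_z^m/m!$ and $y(z)_+=\sum_{m\geq1}y_{-m}z^{m-1}$.
The series $y(z)_-$ is formed by the modes $y_m$, $m\geq0$, with $y_0$ acting by
the scalar $y\cdot\beta$.

Let $p,q$ be the degrees of the polynomials $u_{\alpha},w_{\beta}$, all variables
having degree one, and let $u',w'$ be their parts of top degree. The operators
$y_m$ with $m>0$ lower this degree. Hence the part of $\Psi(z)$ of degree $p+q$
is $u'(z)w'$, where $u'(z)$ is obtained from $u'$ by the substitution
$$y_{-m}\mapsto\partial^{(m-1)}y(z)_+=y_{-m}+O(z).$$
The constant term of $u'(z)w'$ is $u'w'$, which is non-zero since $\cS$ is a
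domain. Thus $\ord\Psi\leq0$.

Multiplication by $E_+(z)\in1+z\cS[[z]]$ does not change the order. Therefore
$\ord Y(u,z)w\leq\alpha\cdot\beta$. Finally, $\alpha\cdot\alpha\leq2n$ and
$\beta\cdot\beta\leq2d$, so $\alpha\cdot\beta\leq2\sqrt{nd}$.
\end{proof}

\subsection{Reduction to lattices}\label{transfer}

\subsubsection{}\label{lememb}
\begin{lem}
There exist a positive definite even lattice $\cL$ and an embedding of vertex
algebras $V\subset V_{\cL}$, preserving conformal weights, such that each
$L(\Lambda)$ is isomorphic to a graded $V$-submodule of $V_{\cL^*}$.
\end{lem}
\begin{proof}
Taking direct sums of lattices, we may assume that $\fg$ is simple.

Let $k=1$. There is a simply laced simple Lie algebra $\tilde{\fg}$ containing
$\fg$ with Dynkin index one: either $\tilde{\fg}=\fg$, or the pair is one of
$$B_n\subset D_{n+1},\quad C_n\subset A_{2n-1},\quad F_4\subset E_6,\quad
G_2\subset D_4.$$
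Let $\cL_1$ be the root lattice of $\tilde{\fg}$. By~\cite{FK}, $V_{\cL_1^*}$ is
the sum of all irreducible integrable highest weight modules of level one over
the affinization of $\tilde{\fg}$. The non-zero dominant weights of level one for
$B_n$, $C_n$, $F_4$, $G_2$ are, respectively, the vector and spinor weights, all
fundamental weights, and the highest weights of the $26$- and $7$-dimensional
modules. Each of them is the restriction of a minuscule weight of $\tilde{\fg}$.
Hence each $L(\Lambda)$ of level one occurs in $V_{\cL_1^*}$.

Let $k\geq2$. Set $\cL:=\cL_1^{\oplus k}$ and let $\hg$ act diagonally. The
diagonal subalgebra of $\fg^{\oplus k}$, at level $(1,\dots,1)$, satisfies (B).
Each class of integral weights modulo $Q$ contains zero or a minuscule weight,
and such a weight is of level one. So, by Theorem~\ref{thmB}, each $L(\Lambda)$
of level $k$ occurs in a tensor product of $k$ modules of level one (this case of
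the theorem goes back to~\cite{KW}). Hence it occurs in $V_{\cL^*}$.

In both cases the vertex subalgebra of $V_{\cL}$ generated by $\fg$ is an
integrable highest weight $\hg$-module, so it is $V$. The space of $\hg$-highest
weight vectors of weight $\Lambda$ in $V_{\cL^*}$ is graded. Any non-zero
homogeneous vector in it generates a graded copy of $L(\Lambda)$.
\end{proof}

On this copy of $L(\Lambda)$ the conformal weight of $V_{\cL^*}$ differs from
$L_0^{\fg}$ by a constant. Thus Lemma~\ref{lemord} has the following consequence.

\subsubsection{}\label{corord}
\begin{cor}
For each eigenvector $w\in L(\Lambda)$ of $L_0^{\fg}$ there exists $d\geq0$ such
that $\ord Y(u,z)w\leq2\sqrt{nd}$ for all $n$ and all non-zero $u\in V$ of
conformal weight $n$.
\end{cor}

\subsection{Proof of Theorem~\ref{thmKW}}
If $b(\Lambda,\lambda)>0$, then $U(\Lambda,\lambda)\neq0$ by~(\ref{asym}).
Conversely, assume that $U:=U(\Lambda,\lambda)\neq0$. Fix a non-zero $w\in U$
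with $T_0w=ew$. On $U$ the operators $L_0^{\fg}$ and $T_0$ differ by a constant,
so we can choose $d$ for $w$ as in Corollary~\ref{corord}.

\subsubsection{}
Set $C:=U(0,0)$. This is the space of vectors in $V$ killed by all $y_m$ with
$y\in\fa$, $m\geq0$, and on it $T_0=L_0^{\fg}$. Let $C_n$ be its component of
conformal weight $n$. Let $U_{\leq m}$ be the sum of the eigenspaces of $T_0$ in
$U$ with eigenvalues at most $m$.

For $u\in C_n$ the field $Y(u,z)$ commutes with $\ha$. Hence the coefficient of
$z^j$ in $Y(u,z)w$ lies in $U$, and $T_0$ acts on it by $n+e+j$. Consider the
linear map which sends $u$ to the sum of these coefficients over all
$j\leq2\sqrt{nd}$. The sum is finite, and its terms have distinct degrees. By
Corollary~\ref{corord} the map is injective. Therefore, for each $\varepsilon>0$,
\begin{equation}\label{dims}
\dim C_n\ \leq\ \dim U_{\leq n+e+2\sqrt{nd}}\ \leq\
\dim U_{\leq(1+\varepsilon)n+e+d/\varepsilon}.
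\end{equation}

\subsubsection{}
For $s>0$ put
$$f_C(s):=\tr_Ce^{-2\pi sT_0},\qquad f_U(s):=\tr_Ue^{-2\pi sT_0}.$$
Clearly, $\dim U_{\leq m}\leq e^{2\pi sm}f_U(s)$. Combining this
with~(\ref{dims}) and summing over $n$, we get
$$f_C\bigl((1+2\varepsilon)s\bigr)\ \leq\
\frac{e^{2\pi s(e+d/\varepsilon)}}{1-e^{-2\pi\varepsilon s}}\;f_U(s).$$
By~(\ref{asym}) and~(\ref{b00}), $s\log f_C(s)\to\pi c/12$ as $s\downarrow0$.
Hence
$$\liminf_{s\downarrow0}\,s\log f_U(s)\ \geq\ \frac{\pi c}{12(1+2\varepsilon)}
\qquad\text{for each }\varepsilon>0.$$

Suppose that $b(\Lambda,\lambda)=0$. Then~(\ref{asym}) gives
$$\limsup_{s\downarrow0}\,s\log f_U(s)\leq\frac{\pi c}{12}-\kappa,$$
which contradicts the previous inequality for small $\varepsilon$. Since
$b(\Lambda,\lambda)$ is real and non-negative, it is positive.\qed

\section{Appendix}

Here we prove the trace inequality used in Proposition~\ref{propE}. Let $\fg$ be
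simple and $\fa\neq\fg$. Let $\fk$ be the Lie algebra of $G$, with the Euclidean
product $\langle y,y'\rangle:=-(y|y')$. We keep the notation $\gamma_i$ of
Section~\ref{sect3}.

\subsection{}\label{lemtr}
\begin{lem}
Let $\sigma$ be an automorphism of $\fk$ whose complexification preserves each
$\fa_i$. Then
$$\frac{\tr_{\fg}(1-\sigma)}{2+h^{\vee}}\ \geq\
\sum_i\frac{\tr_{\fa_i}(1-\sigma)}{2+\gamma_i}.$$
If equality holds, then $\sigma^2=1$.
\end{lem}

\subsubsection{}
Choose an orthonormal basis $\{e_a\}$ of $\fk$, and let $f\in\fk^{\otimes3}$ be
the tensor with coordinates $f_{abc}=\langle[e_a,e_b],e_c\rangle$. For
$R_1,R_2,R_3\in\End\fk$ set
$$\Theta(R_1,R_2,R_3):=\langle(R_1\otimes R_2\otimes R_3)f,f\rangle.$$
Since $f$ is skew-symmetric, the trilinear form $\Theta$ is symmetric. It does
not change if all three arguments are transposed. It also does not change if all
three are multiplied on the right by $\sigma$, because $\sigma$ is orthogonal and
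fixes $f$. The formula for the Killing form gives
\begin{equation}\label{T11}
\Theta(R,1,1)=2h^{\vee}\tr R.
\end{equation}

Let $P_i$ be the orthogonal projection of $\fk$ onto $\fk\cap\fa_i$. Then
$(P_i\otimes P_j\otimes1)f$ is zero for $i\neq j$, and for $i=j$ it is the
structure tensor of $\fk\cap\fa_i$. Hence, if $R$ commutes with all $P_i$,
\begin{equation}\label{TPP}
\Theta(RP_i,P_j,1)=\Theta(R,P_i,P_j)=2\delta_{ij}\,\gamma_i\tr(RP_i).
\end{equation}

\subsubsection{}
Endow $\End\fk$ with the norm $\|R\|^2=\tr(R^tR)$. We claim that
\begin{equation}\label{cas2}
\Theta(R,R,1)+2\|R\|^2\geq0,
\end{equation}
and that equality is possible only for symmetric $R$.

The complexification of $\End\fk$ is the $\fg$-module $\fg\otimes\fg$. The
quadratic form of the Casimir operator on it is
$$\sum_a\|[\ad e_a,R]\|^2=4h^{\vee}\|R\|^2-2\Theta(R,R,1).$$
Let $\theta$ be the highest root, and let $\nu$ be the highest weight of an
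irreducible component of $\fg\otimes\fg$. Then $\nu$ is dominant and $2\theta-\nu$
is a sum of simple roots, so
$$(2\theta|2\theta+2\rho)-(\nu|\nu+2\rho)=(2\theta+\nu+2\rho\,|\,2\theta-\nu)\geq0,$$
with equality only for $\nu=2\theta$. One has
$(2\theta|2\theta+2\rho)=4h^{\vee}+4$, and the unique component with highest
weight $2\theta$ lies in $S^2\fg$. The claim follows.

\subsubsection{Proof of Lemma~\ref{lemtr}}
Put
$$c_i:=\frac{2+h^{\vee}}{2+\gamma_i},\quad P:=\sum_ic_iP_i,\quad D:=1-P,\quad
J:=1-\sigma,$$
and set $t:=\tr J$, $t_i:=\tr(JP_i)$. The operator $D$ is symmetric and commutes
with $\sigma$. We apply~(\ref{cas2}) to $R:=JD$. First,
$$\|R\|^2=2\tr(JD^2)=2\Bigl(t-2\sum_ic_it_i+\sum_ic_i^2t_i\Bigr).$$
Next, the invariance properties of $\Theta$ give
$$\Theta(\sigma D,\sigma D,1)=\Theta(D,D,\sigma^{-1})=\Theta(D,D,\sigma).$$
Using this, and then~(\ref{T11}) and~(\ref{TPP}), we find
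\begin{align*}
\Theta(R,R,1)&=2\Theta(JD,D,1)-\Theta(J,D,D)\\
&=\Theta(J,1,1)-2\Theta(JP,1,1)+2\Theta(JP,P,1)-\Theta(J,P,P)\\
&=2h^{\vee}t-4h^{\vee}\sum_ic_it_i+2\sum_i\gamma_ic_i^2t_i.
\end{align*}
Since $(2+\gamma_i)c_i=2+h^{\vee}$, these formulas add up to
$$\Theta(R,R,1)+2\|R\|^2=2(2+h^{\vee})\Bigl(t-\sum_ic_it_i\Bigr).$$
By~(\ref{cas2}), $t\geq\sum_ic_it_i$, which is the required inequality.

If equality holds, then $R$ is symmetric, that is, $(\sigma-\sigma^{-1})D=0$.
By~(\ref{gam}) all $c_i>1$, so $D$ is invertible. Hence $\sigma^2=1$.\qed

\begin{thebibliography}{MMMM}

\bibitem[DL]{DL} C.~Dong, J.~Lepowsky, {\em Generalized vertex algebras and
relative vertex operators}, Progr. Math. {\bf 112}, Birkh\"auser, 1993.

\bibitem[DRX]{DRX} C.~Dong, L.~Ren, F.~Xu, {\em Coset constructions and
Kac--Wakimoto hypothesis}, preprint, 2024.

\bibitem[DJ]{DJ} D.~Dunbar, K.~Joshi, {\em Maverick examples of coset conformal
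field theories}, Mod. Phys. Lett. A {\bf 8} (1993), 2803--2814.

\bibitem[FK]{FK} I.~B.~Frenkel, V.~G.~Kac, {\em Basic representations of affine
Lie algebras and dual resonance models}, Invent. Math. {\bf 62} (1980), 23--66.

\bibitem[FFRS]{FFRS} J.~Fr\"ohlich, J.~Fuchs, I.~Runkel, C.~Schweigert,
{\em Algebras in tensor categories and coset conformal field theories}, Fortsch.
Phys. {\bf 52} (2004), 672--677.

\bibitem[Ge]{Ge} D.~Gepner, {\em Field identification in coset conformal field
theories}, Phys. Lett. B {\bf 222} (1989), 207--212.

\bibitem[GKO]{GKO} P.~Goddard, A.~Kent, D.~Olive, {\em Virasoro algebras and
coset space models}, Phys. Lett. B {\bf 152} (1985), 88--92.

\bibitem[GK]{GK} M.~Gorelik, V.~G.~Kac, {\em Characters of (relatively)
integrable modules over affine Lie superalgebras}, Japan. J. Math. {\bf 10}
(2015), 135--235. Section numbers refer to the arXiv version of June 2014.

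\bibitem[K1]{K1} V.~G.~Kac, {\em Infinite-dimensional Lie algebras}, third
edition, Cambridge University Press, 1990.

\bibitem[K2]{K2} V.~G.~Kac, {\em Vertex algebras for beginners}, second edition,
Univ. Lecture Ser. {\bf 10}, AMS, 1998.

\bibitem[KP]{KP} V.~G.~Kac, D.~H.~Peterson, {\em Infinite-dimensional Lie
algebras, theta functions and modular forms}, Adv. Math. {\bf 53} (1984),
125--264.

\bibitem[KW]{KW} V.~G.~Kac, M.~Wakimoto, {\em Modular and conformal invariance
constraints in representation theory of affine algebras}, Adv. Math. {\bf 70}
(1988), 156--236.

\bibitem[MS]{MS} G.~Moore, N.~Seiberg, {\em Taming the conformal zoo}, Phys.
Lett. B {\bf 220} (1989), 422--430.

\bibitem[PSW]{PSW} B.~Pedrini, C.~Schweigert, J.~Walcher, {\em New maverick coset
theories}, Phys. Lett. B {\bf 466} (1999), 206--210.

\bibitem[SY]{SY} A.~N.~Schellekens, S.~Yankielowicz, {\em Field identification
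fixed points in the coset construction}, Nucl. Phys. B {\bf 334} (1990), 67--102.

\bibitem[X1]{X1} F.~Xu, {\em Algebraic coset conformal field theories}, Comm.
Math. Phys. {\bf 211} (2000), 1--43.

\bibitem[X2]{X2} F.~Xu, {\em On a conjecture of Kac--Wakimoto}, Publ. Res. Inst.
Math. Sci. {\bf 37} (2001), 165--190.

\end{thebibliography}
\end{document}
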